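\documentclass{amsart}

\usepackage{amsfonts,amssymb,amstext}
\usepackage[a4paper,margin=3.2cm]{geometry}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\slab}{\mathcal{S}}
\newcommand{\area}{\mathcal{A}}
\newcommand{\leb}{\mathcal{L}^2}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Area-minimizing surfaces that are not Lipschitz]{Area-minimizing
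surfaces in the subriemannian Heisenberg group $\hh^1$ that are not
Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Euclidean Lipschitz regularity fails for area-minimizing
boundaries in the Heisenberg group $\hh^1$. We construct a minimizer
which, near each point of a set of positive area, is not a graph over
any plane, and is not a H\"older graph of exponent larger than $1/2$ in
any smooth chart. The same behavior occurs along an interior segment of
the unique solution of the Plateau problem for a suitable $C^\infty$
Jordan curve. In the opposite direction, we prove that every
area-minimizing $t$-graph of bounded variation, continuous or not, is a
Lipschitz surface.
\end{abstract}

\maketitle

\section{Introduction}

Sets minimizing the subriemannian perimeter in the Heisenberg group
$\hh^1$ exist in great generality, by the work of Garofalo and Nhieu
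\cite{gn}. Their boundaries need not be smooth. Examples of low
regularity were found by Pauls \cite{pauls} and by Cheng, Hwang and Yang
\cite{chy}, and Ritor\'e \cite{r} obtained large families of entire
minimizing $t$-graphs, some of which are no better than locally
Lipschitz. Further examples are due to Barone Adesi, Serra Cassano and
Vittone \cite{bsv}, Monti, Serra Cassano and Vittone \cite{msv},
Nicolussi Golo and Ritor\'e \cite{nr}, and Young \cite{y}. Serra Cassano
and Vittone \cite{sv} even exhibited a discontinuous minimizing
$t$-graph. The functions describing these surfaces may be irregular. To
our knowledge, however, in all known examples the surface itself is
locally a Lipschitz graph over a suitable plane.

Euclidean Lipschitz regularity is also where much of the positive theory
begins. It is assumed in the regularity theorems of Capogna, Citti and
Manfredini \cite{ccm} and of Giovannardi and Ritor\'e \cite{gr}, and in
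the Bernstein theorem of Nicolussi Golo and Serra Cassano \cite{ns}.
Monti and Vianello \cite{mv} recover it from a weaker a priori
hypothesis. For $t$-graphs it has been derived from assumptions on the
boundary data, see \cite{chy} and Pinamonti, Serra Cassano, Treu and
Vittone \cite{pstv}.

Our purpose is to decide whether Lipschitz regularity follows from
minimality alone. We prove that it does not for general minimizers, even
when the boundary curve is smooth, and that it does for $t$-graphs.

In section~\ref{sec:step} we build a minimizer in a slab, which we call
a step. It joins two parallel vertical halfplanes and contains one
singular line. Near that line it is made as in \cite{r}, from pairs of
horizontal segments forming opposite angles with the line, except that
the angle varies in the direction excluded there.

In section~\ref{sec:many} we stack infinitely many steps, facing
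alternately up and down. The calibrations of two consecutive steps do
not match. Instead we confine any competitor between two minimizing
barriers that coincide between the steps, and then treat each step
separately. The outcome is Theorem~\ref{th:main}: a minimizer which,
near each point of a set of positive area, is not a graph over any plane.
In one smooth chart it is a $1/2$-H\"older graph, and in no smooth chart
can this exponent be improved. Its horizontal unit normal can be taken
uniformly as close to a constant as we wish, so flatness assumptions do
not restore Lipschitz regularity.

In section~\ref{sec:plateau} we show that smooth boundary values do not
restore it either. Theorem~\ref{th:plateau} provides a $C^\infty$ Jordan
curve bounding exactly one integral current of least area, with the
above behavior along an interior segment.

In section~\ref{sec:graphs} we prove Theorem~\ref{th:graphs}: every
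local minimizer in $BV$ of the area of $t$-graphs has a subgraph with
Lipschitz boundary, with a universal interior estimate. No condition on
boundary values is required. By \cite{r} the conclusion cannot be raised
to $C^1$, and by \cite{sv} the reference plane cannot always be the
$xy$-plane. The proof turns the problem into one of optimal transport.
For planar functions of least gradient this idea is due to G\'orny,
Rybka and Sabra \cite{grs}, see also Dweik and Santambrogio \cite{ds}.

We do not obtain a regularity theorem for arbitrary minimizers. Our
examples minimize in a slab, not in all of $\hh^1$. They also admit
Lipschitz parametrizations, although they are not Lipschitz graphs. We
leave open whether every area-minimizing boundary in $\hh^1$ can be
locally parametrized in this way.

\section{Preliminaries}

We follow the conventions of \cite{r}. The group $\hh^1$ is $\rr^3$, with
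the left invariant frame and contact form
\[
X=\ptl_x+y\,\ptl_t,\qquad Y=\ptl_y-x\,\ptl_t,\qquad T=\ptl_t,\qquad
\omega=dt-y\,dx+x\,dy.
\]
We declare this frame orthonormal. The fields $X$, $Y$ span the
horizontal distribution $\ker\omega$, and $\divv(aX+bY)=Xa+Yb$. The words
Lipschitz and H\"older always refer to the Euclidean distance.

For $f\in L^1_{\mathrm{loc}}$ let $D_Hf:=(Xf,Yf)$, in the sense of
distributions. A set $E$ has \emph{locally finite perimeter} if
$D_H\chi_E$ is a Radon measure. We then write
$D_H\chi_E=-\nu_E\,|\ptl E|$, where $|\ptl E|$ is the perimeter measure
and $\nu_E$ is the outer horizontal unit normal. If $E$ has locally
finite Euclidean perimeter, then $|\ptl E|=|N_H|\,\mathcal H^2$ on the
reduced boundary. Here $N_H$ is the horizontal part of the Riemannian
unit normal and $\mathcal H^2$ is the Riemannian Hausdorff measure. We
use the lower semicontinuity of the perimeter, the coarea formula, and
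the inequality
\begin{equation}
\label{eq:submod}
|\ptl(E\cap F)|(O)+|\ptl(E\cup F)|(O)\le|\ptl E|(O)+|\ptl F|(O)
\end{equation}
for open sets $O$. See \cite{gn}, \cite{fssc} and \cite{sv}.

A set $E$ of locally finite perimeter in an open set $\Om$ is
\emph{area-minimizing} in $\Om$ if
\[
|\ptl E|(O)\le|\ptl F|(O)\qquad\text{whenever }
E\triangle F\Subset O\Subset\Om,\ O\text{ open}.
\]
It is \emph{strictly} area-minimizing if equality forces $F=E$ up to a
null set. A point of a $C^1$ surface is \emph{singular} if the tangent
plane there is $\ker\omega$.

Two changes of the vertical coordinate will be convenient:
\[
\sg:=\frac{t-xy}{2},\qquad s:=\frac{t+xy}{2}=\sg+xy.
\]
We have
\begin{align*}
X&=\ptl_x, & Y&=\ptl_y-x\,\ptl_\sg, & \omega&=2(d\sg+x\,dy)
&&\text{in coordinates }(x,y,\sg),\\
X&=\ptl_x+y\,\ptl_s, & Y&=\ptl_y, & \omega&=2(ds-y\,dx)
&&\text{in coordinates }(x,y,s).
\end{align*}
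In the first system, the translations in the variables $(y,\sg)$ and the
map $(x,y,\sg)\mapsto(-x,y,-\sg)$ preserve the perimeter and the slab
\[
\slab:=\{|x|<1\}.
\]
The translations preserve $\omega$, and the last map changes its sign.

The next lemma is the usual calibration argument, as in \cite{bsv} and
\cite{msv}, together with its equality case.

\begin{lemma}
\label{lem:cal}
Let $M=M(x,y)$ be a bounded function on $\slab$, continuous outside a
set $\Pi$ which is either empty or the plane $\{y=0\}$. Put
\[
V:=\frac{-MX+Y}{\sqrt{1+M^2}},\qquad Z:=X+MY.
\]
Assume that $\divv V=0$ in the sense of distributions. Assume also that
$M$ is smooth on an open set of full measure, inside which every
integral curve of $Z$ can be continued up to $x=1$. If $E$ has locally
finite perimeter in $\slab$, $|\ptl E|(\Pi)=0$ and $\nu_E=V$ at
$|\ptl E|$-almost every point, then $E$ is strictly area-minimizing in
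$\slab$.
\end{lemma}

\begin{proof}
Let $E\triangle F\Subset O\Subset\slab$, with $|\ptl F|(O)<\infty$.
Mollifying the coefficients of $V$ in the variables $(x,y)$ gives smooth
horizontal fields $V_\eps$ on $O$ such that $|V_\eps|\le1$,
$\divv V_\eps=0$, and $V_\eps\to V$ outside $\Pi$. Since $\chi_E-\chi_F$
has compact support in $O$,
\[
\int_O\escpr{V_\eps,\nu_E}\,d|\ptl E|
=\int_O\escpr{V_\eps,\nu_F}\,d|\ptl F|.
\]
In the limit,
\[
|\ptl E|(O)\le\int_{O\setminus\Pi}\escpr{V,\nu_F}\,d|\ptl F|
+|\ptl F|(O\cap\Pi)\le|\ptl F|(O).
\]
If equality holds, then $\nu_F=V$ outside $\Pi$. As $Z$ is orthogonal to
$V$, both $\chi_E$ and $\chi_F$ are invariant under the flow of $Z$ in
the open set where $M$ is smooth. They agree near $x=1$, hence almost
everywhere.
\end{proof}

\begin{example}
\label{ex:barrier}
Let $g:\rr\to\rr$ have Lipschitz constant at most $1/2$, and set
\[
E_g:=\slab\cap\{y<g(\sg)\}.
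\]
We have $X(y-g(\sg))=0$ and $Y(y-g(\sg))=1+xg'(\sg)\ge1/2$, so that
$\nu_{E_g}=Y$. By Lemma~\ref{lem:cal} with $M=0$, the set $E_g$ is
strictly area-minimizing in $\slab$. Minimizers of this type, ruled by
lines with parallel projections, appear in \cite[Example~2.9]{bsv}. They
will serve as barriers.
\end{example}

\section{A building block with one singular line}
\label{sec:step}

From each point of the $x$-axis in $\slab$ we issue the two horizontal
segments whose projections to the $xy$-plane aim at the points $(2,1)$
and $(2,-1)$. These segments make opposite angles with the axis. We
complete them with further segments, aiming at the same two points, until
the planes $y=\pm1$ are reached.

To write this down, fix a smooth function $h:[0,1]\to\rr$ such that
\[
h(m)=\frac1{2m}\ \text{ for }m\ge\tfrac13,\qquad
h'(m)\le-\tfrac92\ \text{ for }m\le\tfrac13,\qquad h(0)=4.
\]
For $|x|<1$ and $|y|\le1$ put $r:=2-x\in(1,3)$ and
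\begin{equation}
\label{eq:U}
U(x,y):=\sgn(y)\,\bigg\{h\bigg(\frac{1-|y|}{r}\bigg)
-\frac{r\,(1+|y|)}{2}\bigg\}.
\end{equation}
Near the axis this becomes
\begin{equation}
\label{eq:Unear}
U(x,y)=\frac{r\,y|y|}{2(1-|y|)},\qquad |y|\le\frac{1+x}{3}.
\end{equation}
Thus $U$ is Lipschitz and locally $C^{1,1}$, and it is smooth on each of
the closed sides of $y=0$. For $y>0$, writing $m=(1-y)/r$, we find
\[
U_y=-\frac{h'(m)}{r}-\frac r2,\qquad
U_x=\frac{m\,h'(m)}{r}+\frac{1+y}{2}.
\]
If $m\ge1/3$, then $U_y=\frac r2\big((1-y)^{-2}-1\big)\ge y$. If
$m\le1/3$, then $U_y\ge(9-r^2)/(2r)\ge1+x$. As $U$ is odd in $y$, we get
for all $y$
\begin{equation}
\label{eq:Uder}
U_y\ge\min\{|y|,1+x\},\qquad
U_x+\sgn(y)\,\frac{1-|y|}{r}\,U_y=y.
\end{equation}

In particular $U(x,\cdot)$ is an increasing homeomorphism from $[-1,1]$
onto $[-2-x,2+x]$. Let $\varphi_0(x,\cdot)$ be its inverse, extended to
$\rr$ by the constants $\pm1$. The \emph{step} is the open set
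\[
G:=\slab\cap\{y<\varphi_0(x,s)\}.
\]
Its boundary in $\slab$ consists of the graph $\{s=U(x,y)\}$, above which
$G$ lies, and of the two halfplanes $\{y=\pm1,\ \pm\sg\ge2\}$. In
coordinates $(x,y,\sg)$ it has the Lipschitz parametrization
\begin{equation}
\label{eq:xi0}
\Xi_0(x,\la):=
\begin{cases}
\big(x,\ \la/2,\ U(x,\la/2)-x\la/2\big), & |\la|\le2,\\
(x,\ \sgn\la,\ \la), & |\la|\ge2.
\end{cases}
\end{equation}
By \eqref{eq:Unear}, the $x$-axis consists of singular points of
$\ptl G$.

For $\mu>0$ let $G_\mu$ be the image of $G$ under
$(x,y,\sg)\mapsto(x,\mu y,\mu\sg)$. This map is one of the anisotropic
automorphisms used in \cite{y}, and it multiplies $s$ by $\mu$. It does
not preserve minimality in general, but it does in our case.

\begin{proposition}
\label{prop:step}
The step has the following properties.
\begin{enumerate}
\item\label{st1} $G_\mu$ is strictly area-minimizing in $\slab$ for
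every $\mu>0$, and $|\nu_{G_\mu}-Y|\le\mu$.
\item\label{st2} $G$ coincides with $\{y<-1\}$ where $\sg<-4$, and with
$\{y<1\}$ where $\sg>4$.
\item\label{st3} There are functions $g_0^\pm$ with Lipschitz constant
$1/2$, both equal to $-1$ on $(-\infty,-8]$ and to $1$ on $[8,\infty)$,
such that $E_{g_0^-}\subset G\subset E_{g_0^+}$.
\end{enumerate}
\end{proposition}

\begin{proof}
To prove \eqref{st1} we apply Lemma~\ref{lem:cal} with
\[
M(x,y):=\sgn(y)\,\frac{\max\{\mu-|y|,0\}}{2-x}.
\]
Outside the planes $y=0$ and $y=\pm\mu$ we have
\[
\divv V=-\frac{M_x+MM_y}{(1+M^2)^{3/2}}=0.
\]
Across these planes the normal component $(1+M^2)^{-1/2}$ of $V$ is
continuous. Hence $\divv V=0$ in the sense of distributions. The integral
curves of $Z$ project to lines that aim at $(2,\pm\mu)$ or are parallel
to the $x$-axis. So they reach $x=1$ without meeting the three planes.

The curved part of $\ptl G_\mu$ is the graph $s=U^\mu(x,y)$, where
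$U^\mu(x,y):=\mu\,U(x,y/\mu)$. By \eqref{eq:Uder}, the horizontal gradient
of $U^\mu-s$ is
\[
(U^\mu_x-y)\,X+U^\mu_y\,Y=U^\mu_y\,(-MX+Y),
\]
and $U^\mu_y>0$ for $y\ne0$. So $\nu_{G_\mu}=V$ there. On the two
halfplanes $\nu_{G_\mu}=Y=V$. Finally, $\ptl G_\mu$ meets $\{y=0\}$ only
along a line. The lemma applies, and $|V-Y|\le|M|\le\mu$.

For \eqref{st2}, note that $\{y<-1\}\subset G\subset\{y<1\}$ in $\slab$.
If $|y|\le1$ and $\pm\sg>4$, then $\pm s>3$, and so
$\varphi_0(x,s)=\pm1$.

For \eqref{st3}, let $g_0^+$ rise linearly from $-1$ to $1$ on
$[-8,-4]$, and let $g_0^-$ do the same on $[4,8]$. Take both functions
constant on the remaining halflines. The inclusions follow from
\eqref{st2}.
\end{proof}

\section{Examples with infinitely many singular lines}
\label{sec:many}

Consider a sequence of pairwise disjoint intervals
\[
J_n=(a_n,\ a_n+40n\mu_n),\qquad\mu_n>0,\quad n\ge1,
\]
whose union is bounded. Then $n\mu_n\to0$. Let $K$ be the set of
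accumulation points of $(a_n)$. It is disjoint from all the $J_n$.

We divide $J_n$ into $2n$ intervals of length $20\mu_n$, with centers
\[
c_{n,j}:=a_n+(20j-10)\,\mu_n,\qquad j=1,\dots,2n.
\]
To each of them we attach a layer and a map,
\begin{align*}
L_{n,j}&:=\slab\cap\{|\sg-c_{n,j}|<10\mu_n\},\\
\Phi_{n,j}(x,y,\sg)&:=\big(\eps_jx,\ \mu_n(y+1),\
c_{n,j}+\eps_j\mu_n\sg\big),\qquad\eps_j:=(-1)^{j+1}.
\end{align*}
The set $G_{n,j}:=\Phi_{n,j}(G)$ is the image of $G_{\mu_n}$ under a
perimeter-preserving symmetry of $\slab$. So it is strictly
area-minimizing in $\slab$. As $\sg$ increases through $L_{n,j}$, this
set passes from $\{y<0\}$ to $\{y<2\mu_n\}$ when $j$ is odd, and back
when $j$ is even. We may therefore define an open set $E\subset\slab$ by
\begin{equation}
\label{eq:E}
E:=
\begin{cases}
G_{n,j} & \text{where }|\sg-c_{n,j}|\le10\mu_n,\\
\{y<0\} & \text{where }\sg\notin\bigcup_nJ_n.
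\end{cases}
\end{equation}
Its boundary in $\slab$ is parametrized over $(-1,1)\times\rr$ by
\begin{equation}
\label{eq:xi}
\Xi(x,\la):=
\begin{cases}
\Phi_{n,j}\Big(\Xi_0\big(\eps_jx,\ \eps_j(\la-c_{n,j})/\mu_n\big)\Big),
& |\la-c_{n,j}|\le10\mu_n,\\
(x,0,\la), & \la\notin\bigcup_nJ_n.
\end{cases}
\end{equation}
The pieces of $\Xi$ are uniformly Lipschitz, and $\Xi(x,\la)=(x,0,\la)$
at the endpoints of each $J_n$. Hence $\Xi$ is Lipschitz, and $E$ has
locally finite Euclidean perimeter in $\slab$. The surface $\ptl E$
contains the singular lines formed by the points
\[
q_{n,j}(x):=(x,\mu_n,c_{n,j}),\qquad|x|<1.
\]
These lines accumulate on the set
\[
B:=\slab\cap\{y=0,\ \sg\in K\}\subset\ptl E.
\]

\begin{theorem}
\label{th:main}
The set $E$ defined by \eqref{eq:E} has the following properties.
\begin{enumerate}
\item\label{m1} $E$ is strictly area-minimizing in $\slab$.
\item\label{m2} $E=\slab\cap\{y<\varphi(x,s)\}$, where $\varphi$ is
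locally H\"older with exponent $1/2$. Moreover
$|\nu_E-Y|\le\sup_n\mu_n$ at $|\ptl E|$-almost every point.
\item\label{m3} No point of $B$ has a neighborhood in which $\ptl E$ is
the graph of a continuous function over an affine plane of the
$(x,y,t)$-space.
\item\label{m4} If $\gamma>1/2$, no point of $B$ has a $C^\infty$ chart
in which $\ptl E$ is the graph of a $C^{0,\gamma}$ function.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with \eqref{m1}. Transport the functions $g_0^\pm$ of
Proposition~\ref{prop:step} to each layer by setting
\[
g^\pm(\sg):=\mu_n\Big(1+g_0^\pm\big(\eps_j(\sg-c_{n,j})/\mu_n\big)\Big),
\qquad|\sg-c_{n,j}|\le10\mu_n,
\]
and put $g^\pm:=0$ outside $\bigcup_nJ_n$. These functions have Lipschitz
constant $1/2$. By Example~\ref{ex:barrier}, the sets
$E^\pm:=E_{g^\pm}$ are strictly area-minimizing. They satisfy
\begin{equation}
\label{eq:lens}
E^-\subset E\subset E^+,\qquad
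E^+\setminus E^-\subset\bigcup_{n,j}\{|\sg-c_{n,j}|\le8\mu_n\}.
\end{equation}

Let $E\triangle F\Subset O\Subset\slab$, with $|\ptl F|(O)<\infty$. The
set $F\cup E^+$ is a competitor for $E^+$, because
$F\setminus E^+\subset F\setminus E$. So \eqref{eq:submod} gives
\[
|\ptl(F\cap E^+)|(O)\le|\ptl F|(O)+|\ptl E^+|(O)-|\ptl(F\cup E^+)|(O)
\le|\ptl F|(O),
\]
and the last inequality is strict unless $F\subset E^+$ up to a null
set. We argue in the same way with $E^-$. It follows that
$F_0:=(F\cap E^+)\cup E^-$ satisfies
\[
|\ptl F_0|(O)\le|\ptl F|(O),
\]
with strict inequality unless $F_0=F$ up to a null set. Moreover
$F_0\triangle E\subset(F\triangle E)\cap(E^+\setminus E^-)$.

Enumerate the layers as $L_1,L_2,\dots$, and call $G_1,G_2,\dots$ the
corresponding steps. Define
\[
F_k:=(F_{k-1}\setminus L_k)\cup(E\cap L_k).
\]
By \eqref{eq:lens}, $F_k\triangle F_{k-1}\Subset O\cap L_k$. Hence
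$(F_{k-1}\cap L_k)\cup(G_k\setminus L_k)$ is a competitor for $G_k$ in
$O\cap L_k$. Since $F_k=G_k$ in $L_k$, we get
\[
|\ptl F_k|(O)\le|\ptl F_{k-1}|(O),
\]
with strict inequality unless $F_k=F_{k-1}$ up to a null set. The
functions $\chi_{F_k}$ converge to $\chi_E$ in $L^1(O)$. By lower
semicontinuity,
\[
|\ptl E|(O)\le\lim_{k\to\infty}|\ptl F_k|(O)\le|\ptl F|(O).
\]
In the case of equality none of the above operations has changed the
set, and so $F=E$ up to a null set. This proves \eqref{m1}.

To prove \eqref{m2}, observe that $s\circ\Xi$ is strictly increasing in
$\la$, and that $y\circ\Xi$ depends only on $\la$. Therefore $\Xi$ is an
embedding and $E=\{y<\varphi(x,s)\}$ for a continuous function $\varphi$.
Let $|x|\le\rho<1$. By \eqref{eq:Uder}, two points of $\ptl E$ in the same
closed layer and with the same $x$ satisfy
\[
|y-y'|^2\le C_\rho\,\mu_n\,|s-s'|.
\]
Since $y\circ\Xi$ vanishes at one end of each layer and outside the
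layers, we obtain $|y-y'|\le C\,|s-s'|^{1/2}$ for any two points of
$\ptl E$ with the same $x$. Changing $x$ at fixed $\la$ leaves $y$
unchanged and changes $s$ in a Lipschitz way. So $\varphi$ is locally
$1/2$-H\"older. The bound on $\nu_E$ in the layers is
Proposition~\ref{prop:step}\eqref{st1}. Elsewhere $X=\ptl_x\Xi$ is tangent
to $\ptl E$, and $\nu_E=Y$.

We turn to \eqref{m3} and \eqref{m4}. Let $p=(x_0,0,\sg_0)\in B$. Suppose
that $(w_1,w_2,w_3)$ is a smooth chart around $p$ in which $\ptl E$ is
the graph $w_3=f(w_1,w_2)$ of a continuous function. After changing the
sign of $w_3$ if necessary, $E=\{w_3<f\}$ near $p$. Put
\[
W:=\frac{\ptl}{\ptl w_3},\qquad\theta:=\omega(W).
\]
From now on $n$ runs along a subsequence such that $a_n\to\sg_0$. For
large $n$ and for $x$ near $x_0$, all the points $q_{n,j}(x)$ lie in the
chart.

Near $q_{n,j}(x)$ the surface is $C^1$, and its tangent plane at this
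point is $\ker\omega$. The vector $T$ points into $E$ when $j$ is odd,
and out of $E$ when $j$ is even. The forward integral curve of $W$ from a
point of $\ptl E$ does not enter $E$. Consequently
\begin{equation}
\label{eq:alt}
(-1)^j\,\theta(q_{n,j}(x))\ge0,\qquad j=1,\dots,2n.
\end{equation}

Suppose that the chart is affine in $(x,y,t)$. Then
$W=W_1\ptl_x+W_2\ptl_y+W_3\ptl_t$ with constant coefficients, and
$\theta=W_3-yW_1+xW_2$ does not depend on $t$. By \eqref{eq:alt} with
$j=1,2$,
\[
W_3-\mu_nW_1+xW_2=0
\]
for all $x$ near $x_0$ and all large $n$. Since $0<\mu_n\to0$, this gives
$W=0$, a contradiction. So \eqref{m3} holds.

Suppose finally that $f\in C^{0,\gamma}$ with $\gamma>1/2$. Fix an
integer $k\ge2$ such that $(2k-1)\gamma>k$. Write $\mu=\mu_n$ and
$q=q_{n,1}(x_0)$. Constants denoted by $C$ will not depend on $n$. The
points $q_{n,j}(x_0)$ are equally spaced, with step $20\mu$, on a vertical
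line. For $2n>k$, the signs in \eqref{eq:alt} and the smoothness of
$\theta$ give
\begin{equation}
\label{eq:theta}
|\theta(q)|\le\bigg|\sum_{j=0}^k(-1)^j\binom kj\,
\theta(q_{n,j+1}(x_0))\bigg|\le C\mu^k.
\end{equation}
Near $q$, the surface $\ptl E$ is the zero set of
\[
\Psi:=s-c_{n,1}-\mu x-\mu\,U(x,y/\mu-1).
\]
At $q$ we have $d\Psi=ds-\mu\,dx=\omega/2$. By \eqref{eq:Unear}, $d\Psi$
has Lipschitz constant at most $C/\mu$ in the ball of radius $\mu/C$
around $q$. Let $\tilde q$ be the point reached from $q$ by the flow of
$W$ at time $\tau:=\mu^k$. Taylor's formula and \eqref{eq:theta} yield
\[
|\Psi(\tilde q)|\le C\Big(|\theta(q)|\,\tau+\frac{\tau^2}{\mu}\Big)
\le C\mu^{2k-1}.
\]
Changing only the coordinate $s$, we find a point $q'\in\ptl E$ within
distance $C\mu^{2k-1}$ of $\tilde q$. In the chart,
\[
w(q')-w(q)=(0,0,\mu^k)+O(\mu^{2k-1}).
\]
Both $q$ and $q'$ are on the graph of $f$, so
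\[
\mu^k-C\mu^{2k-1}\le C\mu^{(2k-1)\gamma}.
\]
This is impossible as $\mu\to0$, and \eqref{m4} follows.
\end{proof}

\begin{example}[A non-Lipschitz set of positive area]
Let $K\subset\rr$ be any nonempty compact set with empty interior. Choose
distinct points $a_n\notin K$, forming a bounded sequence whose set of
accumulation points is $K$. Each $a_n$ is isolated in the closure of the
sequence. Hence the intervals $J_n$ are disjoint when the $\mu_n$ are
small enough. If $K$ is a Cantor set of positive length, then $B$ is a
subset of positive area of the vertical plane $y=0$, and
$|\ptl E|(B)>0$. By Theorem~\ref{th:main}, the minimizing surface
$\ptl E$ is not Lipschitz near any point of $B$. Taking $\sup_n\mu_n$
small, we can make $\ptl E$ uniformly as close to that plane, and
$\nu_E$ uniformly as close to $Y$, as we wish.
\end{example}

\section{An example with smooth boundary}
\label{sec:plateau}

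For a two-dimensional integral current $S$ with compact support in
$\rr^3$, the subriemannian area is
\[
\area(S):=\int|N_H|\,d\|S\|,
\]
where the unit normal and the mass measure are the Riemannian ones. This
functional is subadditive. If $[f]$ is the three-dimensional current
given by an integer-valued $BV$ function $f$ with compact support, then
$\area(\ptl[f])=|D_Hf|(\rr^3)$.

\begin{theorem}
\label{th:plateau}
There are a $C^\infty$ regular Jordan curve $\Gamma\subset\hh^1$ and an
embedded disk $\Sg$ with boundary $\Gamma$, admitting a Lipschitz
parametrization, such that
\begin{enumerate}
\item\label{p1} $\area(S)>\area(\Sg)$ for every compactly supported
integral current $S\ne\Sg$ with $\ptl S=\Gamma$, and
\item\label{p2} $\Sg\setminus\Gamma$ contains a horizontal segment near
no point of which $\Sg$ is a continuous graph over an affine plane, or a
$C^{0,\gamma}$ graph with $\gamma>1/2$ in a smooth chart.
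\end{enumerate}
\end{theorem}

\begin{proof}
We use the construction of section~\ref{sec:many} with
$a_n:=\sum_{i>n}40i\mu_i$, $n\ge0$, and with numbers $\mu_n$ to be chosen
below. Then $J_n=(a_n,a_{n-1})$ and $K=\{0\}$. The curve will cross the
steps of $\ptl E$ while running almost parallel to $X$.

Put $x_n:=\frac14+2^{-n-1}$. Choose a smooth increasing function
$\Lambda_n$ from $[x_{n+1},x_n]$ onto $[0,40n]$, all of whose derivatives
vanish at every point where its value is an integer. Define $\Lambda$ on
$[\frac14,\frac12]$ by $\Lambda(\frac14):=0$ and
\[
\Lambda(x):=a_n+\mu_n\Lambda_n(x),\qquad x\in[x_{n+1},x_n].
\]
By \eqref{eq:xi0} and \eqref{eq:xi}, on this interval
\[
\Xi(\pm x,\Lambda(x))=\big(\pm x,\ \mu_nP_n^\pm(x),\
a_n+\mu_nQ_n^\pm(x)\big),
\]
where the functions $P_n^\pm$, $Q_n^\pm$ do not depend on the sequence
$(\mu_i)$. They are smooth. Indeed, $\Xi$ is smooth on each closed strip
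$i\le(\la-a_n)/\mu_n\le i+1$ with $i$ an integer, and $\Lambda_n$ is flat
when it passes from one strip to the next. For the same reason the pieces
corresponding to consecutive values of $n$ join smoothly. Now choose
$\mu_n>0$ so that
\[
\mu_n\Big(n+\|\Lambda_n\|_{C^n}+\sum_\pm\big(\|P_n^\pm\|_{C^n}
+\|Q_n^\pm\|_{C^n}\big)\Big)\le2^{-n}.
\]
Then $x\mapsto\Xi(\pm x,\Lambda(x))$, $x\in[\frac14,\frac12]$, are two
$C^\infty$ regular arcs. They have contact of infinite order with the
line $\{y=0,\ \sg=0\}$ at one end, and with $\{y=0,\ \sg=a_0\}$ at the
other.

In the $(x,\la)$-plane, complete the two graphs $\la=\Lambda(|x|)$ to a
smooth Jordan curve in $\{|x|<3/4\}$. To do so, join the points
$(\pm\frac14,0)$ by an arc through $\{\la<0\}$, and the points
$(\pm\frac12,a_0)$ by an arc through $\{\la>a_0\}$. Let $D$ be the closed
disk that this curve bounds. On the two added arcs
$\Xi(x,\la)=(x,0,\la)$, so $\Gamma:=\Xi(\ptl D)$ is a $C^\infty$ regular
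Jordan curve. Let $\Sg:=\Xi(D)$, oriented as a part of $\ptl E$. The
segment $(-\frac14,\frac14)\times\{0\}$ lies in the interior of $D$, and
its image lies in $B$. Hence \eqref{p2} follows from
Theorem~\ref{th:main}.

To prove \eqref{p1}, write $S=\Sg+\ptl[f]$, where $f$ is an
integer-valued $BV$ function with compact support. Choose
$\rho\in(3/4,1)$ such that $|Df|$ does not charge the planes
$x=\pm\rho$. Put $f':=f\chi_{\{|x|<\rho\}}$ and $S':=\Sg+\ptl[f']$.
Integration along the integral lines of $X$ gives
\[
\int_{\{|x|=\rho\}}|f|\,d\mathcal H^2\le|Xf|(\{|x|>\rho\}).
\]
The left side is the area of $S'$ in $\{|x|\ge\rho\}$. The right side is
at most the area of $S$ there. Therefore $\area(S')\le\area(S)$.

Take an open set $O\Subset\slab$ containing $\Sg$ and $\supp f'$. In
$\slab$ we have $\ptl[\chi_E+f']=(\ptl[\chi_E]-\Sg)+S'$. By the coarea
formula,
\[
\sum_{i\in\mathbb Z}\big|\ptl\{\chi_E+f'\ge i\}\big|(O)
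=|D_H(\chi_E+f')|(O)\le|\ptl E|(O)-\area(\Sg)+\area(S').
\]
The set with $i=1$ is a competitor for $E$. For $i\ne1$, either the set
or its complement in $\slab$ is relatively compact in $O$, and so has
positive perimeter unless it is null. Theorem~\ref{th:main}\eqref{m1}
then shows that $\area(S')>\area(\Sg)$ unless $f'=0$. If $f'=0$, the
supports of $\Sg$ and $f$ are disjoint, and
$\area(S)=\area(\Sg)+|D_Hf|(\rr^3)$. This exceeds $\area(\Sg)$ unless
$f=0$.
\end{proof}

\section{Regularity of area-minimizing $t$-graphs}
\label{sec:graphs}

The previous examples rely on singular lines of both orientations. A
$t$-graph has only one of them, and we now show that it is always a
Lipschitz surface.

Let $\Om\subset\rr^2$ be open, let $\leb$ be the Lebesgue measure, and
let $J$ be the rotation by $\pi/2$. For $u\in BV_{\mathrm{loc}}(\Om)$ and
$z=(x,y)$, consider the vector measure
\[
N_u:=Du+Jz\,\leb.
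\]
The subgraph $E_u:=\{t<u(z)\}$ satisfies
$|\ptl E_u|(O\times\rr)=|N_u|(O)$ for open sets $O\Subset\Om$, see
\cite{sv}. We call $u$ a \emph{local minimizer} if
$|N_u|(O)\le|N_{u+g}|(O)$ for all such $O$ and all $g\in BV$ with compact
support in $O$. We write $B_R$ for the open disk of radius $R$ centered
at the origin.

We need the following description of minimal flows, for which we refer
to Santambrogio \cite[Chapters~3 and~4, in particular Theorem~4.13]{s}.
Let $C$ be a closed disk, and let $f$ be a finite signed measure on $C$.
Suppose that $v$ has least total variation among the $\rr^2$-valued
measures on $C$ with $\divv v=f$ in $\rr^2$. Then there are a positive
measure $\gamma$ on $C\times C$, with marginals $f^+$ and $f^-$, and a
$1$-Lipschitz function $\psi$ on $C$, such that
\begin{equation}
\label{eq:transport}
v=\int\frac{b-a}{|b-a|}\ \mathcal H^1|_{[a,b]}\ d\gamma(a,b),\qquad
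\psi(b)-\psi(a)=|b-a|\ \text{ on }\supp\gamma.
\end{equation}
The two estimates on segments in the proof below are of a kind familiar
in transport theory, compare \cite{cfm} and \cite{fm}.

\begin{theorem}
\label{th:graphs}
Let $u\in BV_{\mathrm{loc}}(\Om)$ be a local minimizer.
\begin{enumerate}
\item\label{g1} If $\overline B_R\subset\Om$, there is a unit vector
$e\in\rr^2$ such that, as measures on $B_{R/64}$,
\begin{equation}
\label{eq:cone}
\escpr{Du,e}\ge\tfrac78\,|Du|-4R\,\leb.
\end{equation}
\item\label{g2} After modification on a null set, $E_u$ is an open set
with Euclidean Lipschitz boundary in $\Om\times\rr$.
\end{enumerate}
\end{theorem}

\begin{proof}
Replacing $u(z)$ by $R^{-2}u(Rz)$, we may take $R=1$. The measure
$v:=-JN_u$ satisfies $\divv v=2\leb$. Choose a closed disk $C\subset\Om$
and a smooth function $0\le\zeta\le1$, supported in $C$ and equal to $1$
on $B_1$. Then
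\[
f:=\divv(\zeta v)=2\zeta\,\leb+\escpr{\nabla\zeta,v}
\]
is a finite measure, equal to $2\leb$ on $B_1$.

We claim that $\zeta v$ is a minimal flow. Let $w$ be a measure on $C$
with $\divv w=f$. Then $w-\zeta v=-J\,Dg$ for some $g\in BV(\rr^2)$
vanishing outside $C$, and $-JN_{u+g}=w+(1-\zeta)v$. For an open set $O$
with $C\subset O\Subset\Om$, the minimality of $u$ gives
\[
|v|(O)\le|w|(C)+|(1-\zeta)v|(O).
\]
This says that $|\zeta v|(C)\le|w|(C)$, as claimed.

So $\zeta v$ has the form \eqref{eq:transport}. Since $f^-(B_1)=0$, we
have $b\notin B_1$ for all $(a,b)\in\supp\gamma$. Let $\gamma_1$ be the
restriction of $\gamma$ to $\{a\in B_{1/8}\}$, and let
$\gamma_2:=\gamma-\gamma_1$. On $B_1$ we write $v=v_1+v_2$ accordingly.
We shall see that $v_1$ is bounded, and that $v_2$ has an almost constant
direction.

Take two pairs $(a,b)$, $(a',b')$ in $\supp\gamma$ with
$a,a'\in B_{1/8}$, and let $\xi$, $\xi'$ be the unit directions of the
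segments. Since $\psi$ is $1$-Lipschitz and $|b-a|\ge1/2$,
\[
\psi(a')-\psi(a)\ge|b-a|-|b-a'|\ge\escpr{\xi,a'-a}-|a'-a|^2.
\]
Adding the symmetric inequality, we get
$\escpr{\xi-\xi',a-a'}\ge-2|a-a'|^2$. Hence
\[
|(a+\tau\xi)-(a'+\tau\xi')|\ge\tfrac12\,|a-a'|,\qquad
0\le\tau\le\tfrac14.
\]
Let $A\subset B_{1/8}$ be a Borel set. For each such $\tau$, the initial
points $a$ with $a+\tau\xi\in A$ form the image of a subset of $A$ under
a $2$-Lipschitz map. They therefore have measure at most $4\leb(A)$. The
first marginal of $\gamma_1$ is $2\leb$ on $B_{1/8}$, and each of its
segments leaves $B_{1/8}$ before $\tau=1/4$. We conclude that
\begin{equation}
\label{eq:v1}
|v_1|(A)\le\int_0^{1/4}\gamma_1(\{a+\tau\xi\in A\})\,d\tau\le2\,\leb(A).
\end{equation}

Now take two pairs in $\supp\gamma$ with $a,a'\notin B_{1/8}$, whose
segments pass through points $p,p'\in B_{1/64}$. Let $\xi$, $\xi'$ be
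their directions, and put $\ell:=1/16$ and $d:=p-p'$. The points
$p\pm\ell\xi$ and $p'\pm\ell\xi'$ belong to the respective segments, along
which $\psi$ increases at unit rate. So
\begin{align*}
4\ell&=\big(\psi(p+\ell\xi)-\psi(p'-\ell\xi')\big)
+\big(\psi(p'+\ell\xi')-\psi(p-\ell\xi)\big)\\
&\le|\ell(\xi+\xi')+d|+|\ell(\xi+\xi')-d|
\le2\sqrt{\ell^2|\xi+\xi'|^2+|d|^2}.
\end{align*}
It follows that $|\xi-\xi'|\le|d|/\ell\le1/2$, that is,
$\escpr{\xi,\xi'}\ge7/8$. Let $\xi_0$ be the direction of one of these
segments, or any unit vector if there is none. Then
\begin{equation}
\label{eq:v2}
\escpr{v_2,\xi_0}\ge\tfrac78\,|v_2|\qquad\text{on }B_{1/64}.
\end{equation}

Combining \eqref{eq:v1} and \eqref{eq:v2}, and setting $e:=J\xi_0$, we
obtain on $B_{1/64}$
\[
\escpr{N_u,e}=\escpr{v,\xi_0}\ge\tfrac78\,|v|-\tfrac{15}8\,|v_1|
\ge\tfrac78\,|N_u|-\tfrac{15}4\,\leb.
\]
As $|N_u-Du|\le\frac1{64}\leb$ on this disk, \eqref{eq:cone} follows.

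To prove \eqref{g2}, recall that left translations are affine maps of
$\rr^3$ which take subgraphs of local minimizers to subgraphs of local
minimizers. So it suffices to work over a disk $B_{R/64}$ as in
\eqref{g1}. If $|e'-e|<1/2$ and $\kappa>4R$, then \eqref{eq:cone} gives
$\escpr{Du,e'}+\kappa\leb\ge0$. Thus, for each $\tau>0$,
\[
u(z+\tau e')\ge u(z)-\kappa\tau
\]
for almost every $z$ such that both points are in $B_{R/64}$. Within the
cylinder $B_{R/64}\times\rr$, the set $E_u$ is therefore mapped into
itself, up to null sets, by translation along every vector of the open
cone
\[
\{\tau\,(e',-\kappa):\ \tau>0,\ |e'-e|<1/2,\ \kappa>4R\}.
\]
This cone condition implies that $E_u$ agrees locally, up to a null set,
with one side of a Lipschitz graph over the plane orthogonal to
$(e,-8R)$. The Lipschitz constant depends only on $R$.
\end{proof}

\end{document}
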